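\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=.75in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem*{remark}{Remark}

\title{Large deviations and the anisotropic KPZ signature\\ for (2+1)--dimensional random surface growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wolf predicted that a growing two--dimensional surface fluctuates like the Gaussian free field exactly when the Hessian of its growth speed has nonpositive determinant. This paper proves the dichotomy at the level of large deviations. It holds for all monotone, finite--range growth models of Lipschitz surfaces in discrete time, with no solvability assumption. If the speed is saddle--shaped, then from every initial condition a height deviation of order $t$ has probability at most $e^{-ct^2}$, as for the free field. If it is not, and the noise is nondegenerate, then at some slope the probability is at least $e^{-Ct}$.

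The same sign constrains the stationary measures. At an isotropic slope, none of them has a strictly convex surface tension. If one of them has a smooth, uniformly convex surface tension, then the speed is smooth and harmonic for the conformal structure of the associated free field.
\end{abstract}

\section{Introduction}

Several random growth models in 2+1 dimensions are known to have Gaussian free field (GFF) fluctuations. The best understood is the interlacing particle system of Borodin and Ferrari \cite{BF}. Kuan \cite{K} matched this model, along space--like paths, with a quantum random walk on $\mathcal U_q(\mathfrak{gl}_n)$, in order to explore which time--dependent Gaussian fields can have the GFF as their sections. Both works rest on exact formulas. The question behind them comes from physics and concerns models without such formulas: which growth rules lead to the GFF at all?

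Wolf \cite{W} proposed an answer. Let $v(p)$ be the speed at which a surface of slope $p$ grows. The Hessian of $v$ is the nonlinearity in the Kardar--Parisi--Zhang equation \cite{KPZ}. If its determinant is nonpositive (the anisotropic class), the surface should fluctuate like the GFF. If its determinant is positive (the isotropic class), the surface should be much rougher. See \cite[Conjecture 2.1]{T2} for a formulation. On the anisotropic side, the evidence comes from models with explicit distributions \cite{PS,BF,T1,CT,CET}. There the Hessian and the fluctuations are found by separate calculations, and neither is deduced from the other.

This paper shows that the signature of the Hessian determines the order of the large deviations. The models are all the monotone ones, in the sense of section \ref{Models}. Start from a plane of interior slope, and ask that the height at time $t$ differ from its typical value by $\eps t$, with $\eps$ small. Suppose that the noise is nondegenerate and that $v$ is $C^2$ with an invertible Hessian at all interior slopes. Then minus the logarithm of the probability has the following order (Theorem \ref{Speeds}).
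\begin{center}
\begin{tabular}{l|cc}
Hessian of $v$ & surface too high & surface too low\\ \hline
positive definite & $t$ & $t^3$\\
indefinite & $t^2$ & $t^2$\\
negative definite & $t^3$ & $t$
\end{tabular}
\end{center}
The middle row is the order for the GFF, since raising a free field by $\eps t$ on a disc of radius comparable to $t$ costs order $t^2$. The main result, Theorem \ref{Main}, needs no smoothness of $v$. It says that the bound $e^{-ct^2}$ holds from every initial condition if and only if $v$ is saddle--shaped, which for smooth $v$ means $\det v''\leq 0$. If $v$ is not saddle--shaped, then at some slope the cost drops all the way to order $t$.

There are two results on stationary measures (Theorem \ref{Stat}). At a slope with definite Hessian, every stationary measure contains a macroscopic mound or crater of size $L$ with probability at least $e^{-CL}$. This is far more than a GFF or a dimer Gibbs measure allows. In the other direction, suppose a single stationary measure has a smooth surface tension $\sigma$ with positive definite Hessian. Then $v$ is smooth and
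\begin{equation}\label{Harm}
\sigma_{22}v_{11}-2\sigma_{12}v_{12}+\sigma_{11}v_{22}=0 .
\end{equation}
The free field attached to $\sigma$ has action $\frac12\int\nabla f\cdot\sigma''\nabla f$. In coordinates where this field is isotropic, \eqref{Harm} says that the nonlinearity is traceless. After a rotation it is a multiple of $(\partial_1h)^2-(\partial_2h)^2$, which is Wolf's fixed point.

The closest earlier work is by Borodin and Toninelli \cite{BT}. They assume that the hydrodynamic equation preserves the Euler--Lagrange equation of a surface tension, and deduce $\det v''\leq0$ and, for dimer models, the harmonicity of $v$. Here \eqref{Harm} is derived from the stationarity of the microscopic dynamics. The derivation uses conservation of entropy, in the spirit of the Onsager relations of T\'oth and Valk\'o \cite{TV}. The first and last rows of the table have well known counterparts in first and last passage percolation \cite{Ke,CZ,J}. Those models have a formula in terms of optimal paths, and the idea of using many independent parallel strips comes from there. The middle row, for general models, and the equivalence in Theorem \ref{Main} appear to be new. The preliminary hydrodynamic limit combines known ideas from \cite{BS,Re,Zh,GZ}. A heuristic for Wolf's dichotomy based on the evolution of bumps is due to Pr\"ahofer, and is described in \cite{T2}.

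The mechanism is as follows. Speeding up the noise along one line in space--time has probability $e^{-Ct}$, and where $v$ is strictly convex this line feeds a spreading cone. At a saddle, one tries instead to trap the surface below a V--shaped valley, whose walls slope in a concave direction of $v$. There are order $t$ parallel valleys, and each should fail with probability $e^{-ct}$. However, $v$ may be concave only along short segments. The walls are then shallow, and a steep spike could break through all of them at once. To deal with this we introduce the least speed $S(p)$ that is exceeded with probability at most $e^{-ct^2}$, and use $S$ itself to control the walls. It turns out that $S$ is convex wherever it is larger than $v$, and a saddle--shaped $v$ leaves no room for such a region.

Two limitations should be stated. Wolf's conjecture also concerns typical fluctuations, and that part is not proved here. Also, time is discrete and the range is finite. This includes domino shuffling, which is the parallel update version of the Borodin--Ferrari dynamics \cite{BF,No}, but not the continuous time version.

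The paper is arranged as follows. Section \ref{Models} defines the models and their speed. Section \ref{Back} contains the hydrodynamic limit and a comparison with smooth barriers. The two main estimates are in section \ref{Valleys}. Section \ref{GFF} treats stationary measures, and section \ref{Asympt} proves the large deviation theorems.

\section{A class of (2+1)--dimensional growth models}\label{Models}

Let $V\subset\R^2$ be a locally finite set which contains $0$ and is invariant under translation by $\Z^2$. Let $N\subset\R^2$ be a compact convex set with nonempty interior, the set of \textit{slopes}. Write $\Lip(N)$ for the Lipschitz functions on $\R^2$ whose gradient is in $N$ almost everywhere. The \textit{surfaces} form a set $\HH$ of real functions on $V$, closed under translation by $\Z^2$ and under addition of integers.

The \textit{noise} is a family of i.i.d.\ variables $\omega_{t,z}$, with $t\in\Z_{\geq0}$ and $z\in\Z^2$. The surface evolves by $h_{t+1}=\Phi(\omega_t,h_t)$, where $\Phi$ is a measurable map into $\HH$. Assume throughout that for some integer $R\geq1$:
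\begin{itemize}
\item[(A1)] Each $h\in\HH$ is within uniform distance $R$, on $V$, of some $f\in\Lip(N)$. Each $f\in\Lip(N)$ is within distance $R$ of some $h\in\HH$.
\item[(A2)] $\Phi$ commutes with translation by $\Z^2$ and with addition of integers, and $|\Phi(\omega,h)-h|\leq R$.
\item[(A3)] $\Phi(\omega,h)(x)$ only involves the $\omega_z$ with $|z-x|\leq R$. If $h\leq h'$ at all points within distance $R$ of $x$, then $\Phi(\omega,h)(x)\leq\Phi(\omega,h')(x)$.
\end{itemize}
The map $h\mapsto-h$ takes such a model to another one, so statements about upper deviations have mirror images for lower deviations.

Let $\Phi_{s,t}$ be the evolution from time $s$ to time $t$. For $p\in N$ fix $h^p\in\HH$ with $|h^p(x)-p\cdot x|\leq R$, and set
$$
G_p(s,t,x)=(\Phi_{s,t}h^p)(x)-p\cdot x,\qquad G_p(t)=G_p(0,t,0).
$$
The variable $G_p(s,t,x)$ depends only on the noise at times in $[s,t)$ within distance $R(t-s)$ of $x$. By (A2) and (A3),
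\begin{equation}\label{Comp}
h(y)\leq a+p\cdot y\ \text{ for }|y-x|\leq R(t-s)\quad\Longrightarrow\quad(\Phi_{s,t}h)(x)\leq a+p\cdot x+G_p(s,t,x)+R+1,
\end{equation}
and the same holds with both inequalities reversed and $-R-1$ in place of $R+1$. Furthermore,
\begin{equation}\label{Basic}
|G_p(s,t,x)|\leq R(t-s+1),\qquad |G_p(s,t,x)-G_{p'}(s,t,x)|\leq R(t-s)|p-p'|+2R+1 .
\end{equation}
Translation invariance, (A1) and \eqref{Comp} also show that $G_p(s,s+t,x)$ can be coupled to lie within a constant of $G_p(t)$. Below, $c$ and $C$ are positive constants which may change from line to line. They never depend on the large parameters $t,T,L,w$.

\begin{proposition}\label{Speed}
There is an $R$--Lipschitz function $v$ on $N$, called the speed, such that
$$
|\E G_p(t)-v(p)t|\leq C\sqrt{t\log(t+1)}\qquad(t\geq1),
$$
where $C$ depends only on $V,N,R$. For each $\eps>0$ there is $c>0$ such that, for large $t$ and all $p,s,x$,
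$$
\PP\big(|G_p(s,s+t,x)-v(p)t|\geq\eps t\big)\leq e^{-ct}.
$$
\end{proposition}
\begin{proof}
Changing all the noise at one time moves the surface by at most $2R$, and later steps do not increase this distance. With $M(t)=\E G_p(t)$, the bounded differences inequality gives
$$
\PP(|G_p(t)-M(t)|\geq\lambda)\leq2e^{-\lambda^2/(2R^2t)}.
$$
Hence $Y=\max_{|x|\leq Rt}|G_p(0,s,x)-M(s)|$ has mean at most $C\sqrt{s\log(t+1)}$. By \eqref{Comp},
$$
|G_p(s+t)-M(s)-G_p(s,s+t,0)|\leq Y+R+1 .
$$
So $|M(s+t)-M(s)-M(t)|\leq\phi(s+t)$, where $\phi(n)=C\sqrt{n\log(n+1)}$. The de Bruijn--Erd\H{o}s lemma \cite{dBE} states that $M(t)/t$ has a limit whenever $M$ is subadditive up to an increasing error $\phi$ with $\sum\phi(n)/n^2<\infty$. Call the limit $v(p)$. Summing the bound for $|M(2t)-2M(t)|$ over the times $2^it$ gives the rate. The Lipschitz bound follows from \eqref{Basic}.
\end{proof}

Say that an interior slope $\rho$ has \textit{$j$ convex directions} if there are a $j$--dimensional subspace $E\subset\R^2$, a vector $b\in E$ and $\eta>0$ such that
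\begin{equation}\label{Conv}
v(\rho+q)\geq v(\rho)+b\cdot q+\eta|q|^2\qquad\text{for all small }q\in E.
\end{equation}
If this holds with $j=2$, call $\rho$ a \textit{convex point}. Concave directions and concave points are defined using $-v$. The speed is \textit{saddle--shaped} if it has no convex point and no concave point. When $v$ is $C^2$ in the interior of $N$, this is the same as $\det v''\leq0$ there.

Lower bounds on probabilities require that the noise can change the speed. For these, and only these, we assume:
\begin{itemize}
\item[(A4)] The noise takes values in a partially ordered space, and $\Phi$ is nondecreasing in $\omega$. There are a largest value $\oplus$ and a smallest value $\ominus$, both of positive probability. The speeds of the two deterministic models $\omega\equiv\oplus$ and $\omega\equiv\ominus$ satisfy $v^\ominus<v<v^\oplus$ in the interior of $N$.
\end{itemize}
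The strict inequalities cannot be dropped: if $v^\oplus(\rho)=v(\rho)$, then an upper deviation at slope $\rho$ is impossible.

\begin{example}\label{RSOS}
Let $\HH$ be the integer functions on $\Z^2$ whose values at neighboring sites differ by at most $1$, so $N=[-1,1]^2$. Restricted solid--on--solid growth is the rule
$$
\Phi(\omega,h)(x)=\min\Big(h(x)+\omega_x,\ 1+\min_{y\sim x}h(y)\Big)
$$
with nontrivial Bernoulli noise. Then $h_t(0)$ is a minimum over backward paths, so $v$ is concave. It vanishes on $\partial N$, and $v(0)>0$ by a union bound over paths. Maximizing $v(p)+\eta|p|^2$ for small $\eta$ therefore produces a concave point. Here $v^\ominus=0$ and $v^\oplus(p)=1-\|p\|_\infty$. A path which waits whenever the noise is $0$ shows that $v\leq\PP(\omega_x=1)v^\oplus$, so (A4) holds.
\end{example}

\begin{example}
On the same surfaces, take any random local rule which is nondecreasing in $h$ and commutes with addition of integers. Apply it to the even sites and then to the odd sites, each time truncating the new value to the range allowed by the neighbors. After rescaling the lattice, (A1)--(A3) hold. Such models have no exact solution in general, and need not be given by a formula in terms of optimal paths.
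\end{example}

\begin{example}
Domino shuffling with uniform weights satisfies (A1)--(A3), once the heights and the space--time lattice are normalized \cite{Zh}. Its speed is saddle--shaped \cite{BT,CT}.
\end{example}

\section{Background and comparison estimates}\label{Back}

\subsection{Viscosity solutions}

Extend $v$ to an $R$--Lipschitz function on $\R^2$. A continuous function $u(t,x)$ is a \textit{viscosity solution} of $\partial_tu=v(\nabla u)$ if, for smooth $\varphi$, we have $\partial_t\varphi\leq v(\nabla\varphi)$ at local maxima of $u-\varphi$ and the reverse inequality at local minima. It suffices to test strict extrema. We use the following facts from \cite{CL}. For each Lipschitz $f$ there is a unique Lipschitz solution $U_tf$ with initial value $f$. The map $U_t$ commutes with translations and with addition of constants. If $f\leq f'$ on the ball of radius $Rt$ around $x$, then $U_tf(x)\leq U_tf'(x)$. It follows that $U_t$ preserves $\Lip(N)$.

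\begin{proposition}\label{Hydro}
For every $\eps>0$ there is $\kappa>0$ such that the following holds for large $T$. Let $r=\lfloor\kappa T\rfloor$, and suppose the noise satisfies
\begin{equation}\label{Good}
|G_p(t-r,t,x)-v(p)r|\leq\kappa r\qquad\text{for all }p\in N,\quad r\leq t\leq T,\quad |x|\leq T/\kappa .
\end{equation}
Then $|h_T(0)-U_Tf(0)|<\eps T$ for all $h_0\in\HH$ and $f\in\Lip(N)$ with $|h_0-f|\leq R$. The event \eqref{Good} has probability at least $1-e^{-cT}$.
\end{proposition}
\begin{proof}
If not, there is a sequence of counterexamples with $\kappa\to0$ and $\kappa T\to\infty$, and we may assume $|f(0)|\leq1$. By (A1) and (A2), along a subsequence the functions $T^{-1}h_{tT}(xT)$ converge locally uniformly to a Lipschitz function $u$ on $[0,1]\times\R^2$, with $u(t,\cdot)\in\Lip(N)$.

Let $u-\varphi$ have a strict local maximum at $(t_0,x_0)$, where $0<t_0<1$. Then $p=\nabla\varphi(t_0,x_0)$ lies in $N$. The function $h_t(x)-T\varphi(t/T,x/T)$ has a maximum, over a macroscopic neighborhood, at a point with $(t,x)/T\to(t_0,x_0)$. For $|x'-x|\leq Rr$ this gives
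$$
h_{t-r}(x')\leq h_t(x)+p\cdot(x'-x)-r\,\partial_t\varphi(t_0,x_0)+o(r).
$$
By \eqref{Comp} and \eqref{Good}, $\partial_t\varphi(t_0,x_0)\leq v(p)$. Local minima are treated in the same way. So $u$ is the viscosity solution with initial value $u(0,\cdot)$, and so is the limit of the rescaled $U_tf$. This is a contradiction.

By \eqref{Basic} it is enough to check \eqref{Good}, with $\kappa r/2$ on the right, for finitely many slopes. The last claim then follows from Proposition \ref{Speed} and a union bound.
\end{proof}

\subsection{Barriers and backward paths}\label{Paths}

Fix a subspace $E\subset\R^2$ with orthogonal projection $\Pi$. Fix $\rho\in N$, $a\in\R$, $b\in E$ and $d>0$ such that $\rho+q\in N$ for all $q\in E$ with $|q|\leq d$. For $z\in E$, a large width $w$ and a choice of sign, define the \textit{barrier}
$$
\psi(t,x)=\rho\cdot x+at\pm d\,m,\qquad\text{where}\quad y=\Pi x+bt-z,\quad m=\sqrt{w^2+|y|^2}.
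$$
Its derivatives are
\begin{equation}\label{Deriv}
\nabla\psi=\rho+q,\qquad\partial_t\psi=a+b\cdot q,\qquad\text{where }q=\pm d\,y/m .
\end{equation}

Given $\kappa>0$, set $r=r(t,x)=\lfloor\kappa m\rfloor$. We take $w\geq1/\kappa$, so that $r\geq\kappa m/2$. A \textit{path} starts at $(T,0)$. From $(t,x)$ it makes a \textit{step} of \textit{duration} $r$ to a point $(t-r,x')$, where $x'\in V$ and $|x'-x|\leq Rr$. It stops when $t<r$. A \textit{marked path} is a path together with a subset of its steps. Given $\gamma>0$, the step from $(t,x)$ is \textit{bad} if
$$
\pm\big(G_{\nabla\psi}(t-r,t,x)-r\,\partial_t\psi\big)>-\gamma r,
$$
where the derivatives are taken at $(t,x)$. This event depends only on the noise at times in $[t-r,t)$ within distance $Rr$ of $x$. Call this the noise \textit{used} by the step.

\begin{lemma}\label{Path}
Given $\gamma$, there are $C$ and $\kappa\leq\frac1{4(R+|b|)}$, not depending on $w,z,T$, such that for large $w$:

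(1) For every realization of the noise, there is a path whose bad steps have a total duration $\tau$ with
$$
\pm\big(G_\rho(T)-\psi(T,0)\big)\leq R+C\tau .
$$

(2) There are at most $\exp(CT\,w^{-1}\log w)$ marked paths.
\end{lemma}
\begin{proof}
(1) Take the sign $+$; the other case is symmetric. During a step $y$ changes by at most $m/4$, and the second derivatives of $\psi$ are at most $C/m$. So for small $\kappa$ and $|x'-x|\leq Rr$,
$$
|\psi(t-r,x')-\psi(t,x)+r\,\partial_t\psi-\nabla\psi\cdot(x'-x)|\leq Cr^2/m\leq\gamma r/2 .
$$
Start from $h_0=h^\rho$ and let $D(t,x)=h_t(x)-\psi(t,x)$. From $(t,x)$, step to an allowed point $x'$ which maximizes $D(t-r,x')$. For large $w$ we have $\gamma r/2\geq R+1$, so \eqref{Comp} with $p=\nabla\psi$ gives
$$
D(t,x)\leq D(t-r,x')+\big[G_{\nabla\psi}(t-r,t,x)-r\,\partial_t\psi+\gamma r\big].
$$
The bracket is at most $0$ unless the step is bad, and it is always at most $Cr$ by \eqref{Basic}. At the final point of the path $t<\kappa m$. There $D\leq R(t+1)+|a|t-dm\leq R$, provided $\kappa(R+|a|)\leq d$.

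(2) A step of duration $r$ can be chosen and marked in at most $Cr^2$ ways. Make these choices uniformly at random. The durations $r_i$ are at least $\kappa w/2$ and sum to at most $T$. So each marked path has probability at least $\prod_i(Cr_i^2)^{-1}\geq\exp(-CT\,w^{-1}\log w)$.
\end{proof}

\section{Valleys and defects}\label{Valleys}

For $k\in\{1,2\}$ and $p\in N$, define
$$
S_k(p)=\inf\Big\{a:\ \text{for some }c>0,\quad\PP(G_p(t)\geq at)\leq e^{-ct^{1+k}}\ \text{ for all large }t\Big\}.
$$

\begin{lemma}\label{Thresh}
The function $S_k$ is Lipschitz and $S_k\geq v$, with equality on $\partial N$. For each $\gamma>0$ there is $c>0$ such that, for large $t$ and all $p,s,x$,
\begin{equation}\label{Unif}
\PP\big(G_p(s,s+t,x)\geq(S_k(p)+\gamma)t\big)\leq e^{-ct^{1+k}}.
\end{equation}
\end{lemma}
\begin{proof}
By Proposition \ref{Speed} and \eqref{Basic}, $v\leq S_k\leq R$ and $S_k$ is Lipschitz. By \eqref{Basic} again, it is enough to check \eqref{Unif} on a finite net of slopes, where it holds by definition.

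Let $p\in\partial N$, and let $n$ be an outward unit normal to $N$ at $p$. For $f\in\Lip(N)$, the function $f(x)-p\cdot x$ is nonincreasing in the direction $n$. Let $x_i\in\Z^2$ be a point nearest to $-5iRt\,n$. By (A1), $G_p(t)\leq G_p(0,t,x_i)+C$ for every $i\geq1$. The variables on the right are independent, and for large $t$ each is below $(v(p)+\eps)t$ with probability at least $1/2$. So $G_p(t)\leq(v(p)+\eps)t+C$ almost surely, and $S_k(p)=v(p)$.
\end{proof}

The next proposition is the main step. Its hypothesis on $S_k$ is made only on the boundary of a segment or disc. Inside, it only involves the ordinary speed.

\begin{proposition}\label{Valley}
Let $E$ have dimension $k\in\{1,2\}$, and let $\rho,a,b,d$ be as in section \ref{Paths}. Suppose that for $q\in E$,
$$
v(\rho+q)<a+b\cdot q\ \text{ when }|q|\leq d,\qquad S_k(\rho+q)<a+b\cdot q\ \text{ when }|q|=d .
$$
Then $S_k(\rho)\leq a$.
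\end{proposition}
\begin{proof}
Use barriers with the sign $+$. By continuity there are $\gamma>0$ and $A>1$ with the following properties. First, $a+b\cdot q\geq v(\rho+q)+2\gamma$ for all $|q|\leq d$. Second, $a+b\cdot q\geq S_k(\rho+q)+2\gamma$ when $d^2(1-A^{-2})\leq|q|^2\leq d^2$. By \eqref{Deriv}, the second case applies when $m\geq Aw$. Take $\kappa$ from Lemma \ref{Path}, and fix $\eps>0$. Constants may now depend on $\eps$, but still not on $w$.

If $m\geq Aw$, then \eqref{Unif} shows that a step is bad with probability at most $e^{-cr^{1+k}}$. If $m<Aw$, then Proposition \ref{Speed} gives the bound $e^{-cr}$, and in this case $r\leq\kappa Aw$. So for large $w$, in both cases,
\begin{equation}\label{Bad}
\PP(\text{a given step of duration }r\text{ is bad})\leq\exp\big(-c\,r^{1+k}/w^k\big).
\end{equation}

Identify $E$ with $\R^k$, and consider all the barriers with
$$
z=bT+z',\qquad z'\in w\Z^k,\quad|z'|\leq\frac{\eps T}{4d}.
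$$
For large $T$ their number is between $c(T/w)^k$ and $C(T/w)^k$, and each has $\psi(T,0)\leq(a+\eps/3)T$. Suppose that $G_\rho(T)\geq(a+\eps)T$. By Lemma \ref{Path}(1), every one of these barriers then has a path whose bad steps have total duration at least $c_1T$. Mark these steps. By Lemma \ref{Path}(2), the number of ways to choose one marked path for each barrier is at most
\begin{equation}\label{Count}
\exp\Big(C\,\frac{T^{1+k}}{w^k}\cdot\frac{\log w}{w}\Big).
\end{equation}

Fix one such choice, with marked duration at least $c_1T$ on every path. We bound the probability that all marked steps are bad. Map space--time to $\R\times E$ by $(t,x)\mapsto(t,\Pi x+bt)$. To a marked step from $(t,x)$, of duration $r$ and belonging to the barrier $z$, associate the ball in $\R\times E$ with center $(t,z)$ and radius $A'r$. Both $|y|$ and $w$ are at most $m\leq2r/\kappa$. So if $A'$ is a large constant, not depending on $w$, this ball contains two sets:
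\begin{itemize}
\item the image of the space--time positions of the noise used by the step;
\item the box $(t-r,t]\times(z+[0,w)^k)$.
\end{itemize}
The boxes of different marked steps are disjoint. Their total volume is at least $c(T/w)^k\cdot w^k\cdot c_1T=cT^{1+k}$. By the Vitali covering lemma, there is a subfamily of disjoint balls whose durations satisfy $\sum r^{1+k}\geq cT^{1+k}$. The corresponding steps use disjoint sets of noise variables. By independence and \eqref{Bad}, they are all bad with probability at most $\exp(-cT^{1+k}/w^k)$.

Now fix $w$ so large that the exponent in \eqref{Count} is at most half of this one. A union bound gives
$$
\PP\big(G_\rho(T)\geq(a+\eps)T\big)\leq\exp\big(-cT^{1+k}/(2w^k)\big)
$$
for all large $T$. Hence $S_k(\rho)\leq a+\eps$, and $\eps$ was arbitrary.
\end{proof}

With the opposite sign, the barrier is a cone or a ridge. It can be held up by changing the noise near its top.

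\begin{proposition}\label{Defect}
Assume (A4), and let the interior slope $\rho$ have $j$ convex directions, where $j\in\{0,1,2\}$. Then there are $\eps>0$ and sets $\mathcal T_T$ of at most $CT^{3-j}$ noise variables, located within distance $RT$ of the origin, such that
$$
\PP\big(G_\rho(T)\geq(v(\rho)+\eps)T\ \big|\ \omega\equiv\oplus\text{ on }\mathcal T_T\big)\longrightarrow1\qquad\text{as }T\to\infty .
$$
\end{proposition}
\begin{proof}
Take $E,b,\eta$ from \eqref{Conv} and a small $d>0$. Use the barrier with the sign $-$ and
$$
s=\eta d^2/4,\qquad a=v(\rho)+s,\qquad z=bT,\qquad\gamma=s/2 .
$$
If $|y|\geq w$, then $|q|^2\geq d^2/2$, so \eqref{Conv} and \eqref{Deriv} give $v(\nabla\psi)\geq\partial_t\psi+2\gamma$. Since $v^\oplus(\rho)>v(\rho)$, we can take $d$ so small that $v^\oplus(\nabla\psi)\geq\partial_t\psi+2\gamma$ everywhere.

Let $\mathcal T_T$ consist of the $\omega_{t,x}$ with $0\leq t<T$, $|x|\leq RT$ and $|y(t,x)|\leq2w$. Condition on these being $\oplus$. The noise variables remain independent. A step from a point with $|y|<w$ only uses noise in $\mathcal T_T$. For large $w$ it is not bad, by Proposition \ref{Speed} for the deterministic model. Any other step is bad with probability at most $e^{-cr}$, because the conditioning only increases $G_p$.

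The steps of one path use noise at different times. So for any $\delta>0$, Lemma \ref{Path}(2) shows that some path has bad duration at least $\delta T$ with probability at most
$$
\exp\big(CT\,w^{-1}\log w-c\delta T\big).
$$
Choose $\delta$ small compared with $s$, and then fix $w$ so that this tends to $0$. Outside this event, Lemma \ref{Path}(1) gives
$$
G_\rho(T)\geq aT-dw-R-C\delta T\geq(v(\rho)+s/2)T
$$
for large $T$. With $w$ fixed, $\mathcal T_T$ has at most $CT^{3-j}$ elements.
\end{proof}

\section{Connections to the Gaussian free field}\label{GFF}

A \textit{stationary measure of slope $\rho$} is an invariant probability measure $\mu$ on surfaces modulo addition of integers, such that
$$
L^{-1}\max_{|x|\leq L}|h(x)-h(0)-\rho\cdot x|\to0\qquad\text{in $\mu$--probability.}
$$
Call $f$ a \textit{profile} if it has compact support and $\rho\cdot x+f(x)$ is in $\Lip(N)$. Let $\mathcal N(f,A,\delta,L)$ be the event that, for some constant $a$,
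$$
|h(x)-\rho\cdot x-Lf(x/L)-a|\leq\delta L\qquad\text{for all }|x|\leq AL .
$$
Let $\sigma$ be a continuous convex function on $N$. Say that $\mu$ has \textit{surface tension} $\sigma$ if, for every $A$ and every profile $f$ supported in $\{|x|<A\}$,
\begin{equation}\label{Tension}
\lim_{\delta\downarrow0}\ \lim_{L\to\infty}L^{-2}\log\mu\big(\mathcal N(f,A,\delta,L)\big)=-I(f),\qquad I(f)=\int\big[\sigma(\rho+\nabla f)-\sigma(\rho)\big]dx .
\end{equation}
Here the inner limit may be either $\liminf$ or $\limsup$, and both must give the same answer. This is the form that the variational principle takes for Gibbs measures of dimer models \cite{CKP} and of other gradient models \cite{Sh}. The second order term of $I$ is the action of a GFF.

Finally, let $\mathcal M(\eps,\delta,L)$ be the event that there is a \textit{mound}: for some constant $a$,
$$
h(0)\geq a+\eps L,\qquad|h(x)-\rho\cdot x-a|\leq\delta L\quad\text{for }L\leq|x|\leq2L .
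$$

\begin{theorem}\label{Stat}
Let $\mu$ be a stationary measure of interior slope $\rho$.

(1) Assume (A4), and let $\rho$ be a convex point. There are $\eps>0$ and $C$ such that, for every $\delta>0$ and all large $L$,
$$
\mu(\mathcal M(\eps,\delta,L))\geq e^{-CL}.
$$
In particular $\mu$ does not have a strictly convex surface tension. The same holds at a concave point, with the mound replaced by a crater.

(2) Suppose $\mu$ has a surface tension $\sigma$. Let $\Omega\subset N$ be a convex open set containing $\rho$, on which $\sigma$ is smooth with positive definite Hessian. Then $v$ is smooth on $\Omega$ and satisfies \eqref{Harm} there. At each point of $\Omega$, either $v''=0$ or $\det v''<0$.
\end{theorem}
\begin{proof}
(1) Let $T=\lfloor L/3R\rfloor$. Sample $h_0$ from $\mu$, and condition the noise as in Proposition \ref{Defect} with $j=2$. The conditioning event has probability at least $e^{-CT}$. By \eqref{Comp}, with high probability
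$$
h_T(x)=h_0(0)+\rho\cdot x+G_\rho(0,T,x)+o(L)\qquad\text{uniformly for }|x|\leq2L .
$$
When $|x|\geq L$, the variable $G_\rho(0,T,x)$ does not involve $\mathcal T_T$. So with high probability it equals $v(\rho)T+o(L)$ on the whole annulus, by Proposition \ref{Speed}. At $x=0$ it exceeds $v(\rho)T$ by a fixed multiple of $L$. Thus $h_T$ has a mound with conditional probability tending to $1$. Without the conditioning $h_T$ has law $\mu$, which proves the bound.

Now suppose that $\mu$ has a strictly convex surface tension. The profiles supported in $\{|x|\leq1\}$ with $f(0)\geq\eps$ form a compact set. By Jensen's inequality, $I(f)>0$ on this set. So each such $f$ has a $\delta_f$ with $\mu(\mathcal N(f,2,\delta_f,L))\leq e^{-c_fL^2}$ for large $L$. By (A1) and compactness, finitely many of these events cover $\mathcal M(\eps,\delta,L)$ when $\delta$ is small and $L$ is large. This contradicts the lower bound.

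(2) Let $f$ be a smooth profile supported in $\{|x|<A\}$, with $\rho+\nabla f\in\Omega$. For $0<t\leq1$ define
$$
f_t=U_t(\rho\cdot x+f)-\rho\cdot x-v(\rho)t .
$$
This is a profile supported in $\{|x|<A+R\}$. Suppose $h_0\in\mathcal N(f,A+3R,\delta,L)$. By (A3), Proposition \ref{Hydro} and a union bound, $h_{\lfloor tL\rfloor}$ lies in $\mathcal N(f_t,A+2R,2\delta,L)$ with probability at least $1/2$ for large $L$. Stationarity and \eqref{Tension} therefore give
\begin{equation}\label{HThm}
I(f_t)\leq I(f).
\end{equation}
Comparing $f$ with its tangent plane on a ball of radius $Rt$ shows that, uniformly in $x$,
$$
f_t-f=t\,\big[v(\rho+\nabla f)-v(\rho)\big]+O(t^2).
$$
Write $B_{ij}=v\,\sigma_{ij}$ and $J(f)=\int\sum_{i,j}B_{ij}(\rho+\nabla f)\,f_{ij}\,dx$. By convexity of $\sigma$ and an integration by parts,
$$
I(f_t)-I(f)\geq-\int(f_t-f)\,\mathrm{div}\big[\nabla\sigma(\rho+\nabla f)\big]dx=-tJ(f)+O(t^2).
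$$
The term containing $v(\rho)$ has dropped out because the divergence has integral zero. By \eqref{HThm}, $J(f)\geq0$. Replacing $f(x)$ by $-f(-x)$ preserves the range of the gradient and changes the sign of $J$. Hence $J(f)=0$.

Next we move this identity to any $p\in\Omega$. For small $\delta>0$, let $f$ be a fine mollification of
$$
\max\big(0,\ \min(1+(p-\rho)\cdot x,\ 2-\delta|x|)\big).
$$
Since $\Omega$ is convex, $\rho+\nabla f\in\Omega$. Also $\rho+\nabla f=p$ near the origin. Subtract $J(f)=0$ from $J(f+g)=0$, where $g$ is supported near the origin. This gives
\begin{equation}\label{Null}
\int\sum_{i,j}B_{ij}(p+\nabla g)\,g_{ij}\,dx=0 .
\end{equation}
By scaling, \eqref{Null} holds for all $g\in C_c^\infty(\R^2)$ with $p+\nabla g\in\Omega$. For $g$ with small gradient we may mollify \eqref{Null} in $p$, so that $B$ is replaced by a smooth function. Replace $g$ by $\lambda g$ and take the coefficient of $\lambda^3$:
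$$
\sum_{i,j,k,l}\partial_k\partial_lB_{ij}(p)\int g_kg_lg_{ij}\,dx=0 .
$$
Let $\Theta=\int g_1^2g_{22}$. Integration by parts gives $\int g_2^2g_{11}=\Theta$ and $\int g_1g_2g_{12}=-\Theta/2$, and shows that all the other integrals vanish. If $g=\chi(x_1)\chi(x_2)$ for a nonzero bump function $\chi\geq0$, then $\Theta=-2(\int\chi\chi'^2)^2\neq0$. Removing the mollifier, we obtain
$$
\partial_1^2(v\sigma_{22})-2\partial_1\partial_2(v\sigma_{12})+\partial_2^2(v\sigma_{11})=0
$$
in the sense of distributions on $\Omega$. This is an elliptic equation for $v$ with smooth coefficients, so $v$ is smooth. When it is expanded, the terms of order zero and one in $v$ cancel, leaving \eqref{Harm}. Finally, \eqref{Harm} says that $(\sigma'')^{-1/2}v''(\sigma'')^{-1/2}$ has trace zero. So this matrix is either zero or has negative determinant.
\end{proof}

\section{Asymptotic Large Deviations}\label{Asympt}

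For a surface started from the plane of slope $\rho$, write
$$
P^\pm(\rho,\eps,t)=\PP\big(\pm(G_\rho(t)-v(\rho)t)\geq\eps t\big).
$$

\begin{theorem}\label{Speeds}
The following bounds hold for all large $t$.

(1) Let $\rho\in N$ and $\eps>0$. If $v$ has no convex point, then $P^+(\rho,\eps,t)\leq e^{-ct^2}$. If $v$ is concave, then $P^+(\rho,\eps,t)\leq e^{-ct^3}$.

(2) Assume (A4). If the interior slope $\rho$ has $j$ convex directions and $\eps$ is small, then $P^+(\rho,\eps,t)\geq e^{-Ct^{3-j}}$.

Both statements hold for $P^-$ after exchanging the words convex and concave.
\end{theorem}
\begin{proof}
Part (2) follows from Proposition \ref{Defect}, since the event conditioned on has probability at least $e^{-Ct^{3-j}}$. The statements for $P^-$ follow by applying $h\mapsto-h$.

For (1) we prove slightly more. Let $g\geq v$ be continuous on $N$. We claim that
\begin{equation}\label{Hull}
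S_1\leq g\ \text{ if $g$ has no convex point},\qquad S_2\leq g\ \text{ if $g$ is concave}.
\end{equation}
Part (1) is the case $g=v$. Suppose that $S_k>g$ somewhere. For small $\eta>0$, the function $S_k(p)-g(p)+\eta|p|^2$ then attains its maximum at a slope $\rho$ with $S_k(\rho)>g(\rho)\geq v(\rho)$. By Lemma \ref{Thresh}, $\rho$ is an interior slope. Maximality gives
\begin{equation}\label{Touch}
g(\rho+q)-g(\rho)\geq S_k(\rho+q)-S_k(\rho)+2\eta\,\rho\cdot q+\eta|q|^2 .
\end{equation}

Let $k=1$. Take any segment in a small neighborhood of $\rho$, and the affine function which agrees with $S_1$ at its two ends. By continuity, this function lies above $v$ on the segment. Add an arbitrarily small positive constant to it and apply Proposition \ref{Valley}. This shows that $S_1$ at the midpoint is at most the average of its values at the ends. So $S_1$ is convex near $\rho$, and has a supporting plane from below at $\rho$. By \eqref{Touch}, $\rho$ is a convex point of $g$, which is a contradiction.

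Let $k=2$. The concave function $g$ has a supporting plane from above at $\rho$. By \eqref{Touch}, there is $b$ such that
$$
S_2(\rho+q)\leq S_2(\rho)+b\cdot q-\eta|q|^2 .
$$
For small $d$, Proposition \ref{Valley} applies with $a=S_2(\rho)-\eta d^2/2$. It gives $S_2(\rho)\leq a$, again a contradiction.
\end{proof}

If $v$ is $C^2$ with invertible Hessian in the interior of $N$, then the signature of the Hessian is constant. Theorem \ref{Speeds} and the bound $e^{-ct}$ from Proposition \ref{Speed} then give all six entries of the table in the introduction. In general we have the following dichotomy.

\begin{theorem}\label{Main}
For a growth model satisfying (A1)--(A4), the following are equivalent.

(a) The speed $v$ is saddle--shaped.

(b) For every $\eps>0$ there is $c>0$ such that, for all large $t$,
$$
\PP\big(|h_t(0)-U_tf(0)|\geq\eps t\big)\leq e^{-ct^2},
$$
uniformly over all $h_0\in\HH$ and $f\in\Lip(N)$ with $|h_0-f|\leq R$.

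(c) For every interior slope $\rho$ and every $\eps>0$, both $t^{-1}\log P^+(\rho,\eps,t)$ and $t^{-1}\log P^-(\rho,\eps,t)$ tend to $-\infty$.

The implication from (a) to (b) does not require (A4).
\end{theorem}
\begin{proof}
Assume (a). By \eqref{Hull}, $S_1=v$, and the same is true for the reflected model. So \eqref{Unif} and its mirror image bound the probability that $|G_p(t-r,t,x)-v(p)r|\geq\kappa r/2$ by $e^{-cr^2}$. By a union bound over $t$, $x$ and a finite net of slopes, the event \eqref{Good} fails with probability at most $e^{-cT^2}$. Now (b) follows from Proposition \ref{Hydro}.

Taking $f(x)=\rho\cdot x$ shows that (b) implies (c). If (a) fails, then $v$ has a convex or a concave point, and Theorem \ref{Speeds}(2) with $j=2$ shows that (c) fails.
\end{proof}

\begin{remark}
Theorem \ref{Stat}(2) gives a way to verify (a) without computing $v$. It is enough to have one stationary measure whose surface tension is smooth, with positive definite Hessian, in the whole interior of $N$. For instance, (b) holds for every dynamics satisfying (A1)--(A3) which preserves a Gibbs measure of uniform domino tilings with interior slope.
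\end{remark}

\begin{remark}
The upper bounds are stable under perturbations which destroy any solvable structure. Consider two models with the same $V,N,\HH,R$ and speeds $v,v'$. Suppose they can be coupled so that, at each site and time, the two update rules agree with probability at least $1-\delta$. By Proposition \ref{Speed}, for every $t\geq2$,
$$
\sup_N|v-v'|\leq C\sqrt{t^{-1}\log t}+C\delta t^3 .
$$
Hence $\sup_N|v-v'|\leq\eps(\delta)$, where $\eps(\delta)\to0$ as $\delta\to0$. If $v$ is saddle--shaped, apply \eqref{Hull} to the second model with $g=v+\eps(\delta)$, and likewise to its reflection. Then in the second model $P^\pm(\rho,\eps,t)\leq e^{-ct^2}$ for every $\eps>2\eps(\delta)$.
\end{remark}

\begin{thebibliography}{CKP}
\bibitem[BS]{BS} G. Barles and P. E. Souganidis, Convergence of approximation schemes for fully nonlinear second order equations, \textit{Asymptotic Anal.} 4 (1991).
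\bibitem[BF]{BF} A. Borodin and P. L. Ferrari, Anisotropic growth of random surfaces in 2+1 dimensions, \textit{Comm. Math. Phys.} 325 (2014).
\bibitem[BT]{BT} A. Borodin and F. L. Toninelli, Two--dimensional anisotropic KPZ growth and limit shapes, \textit{J. Stat. Mech.} (2018).
\bibitem[dBE]{dBE} N. G. de Bruijn and P. Erd\H{o}s, Some linear and some quadratic recursion formulas II, \textit{Indag. Math.} 14 (1952).
\bibitem[CET]{CET} G. Cannizzaro, D. Erhard and F. L. Toninelli, Weak coupling limit of the anisotropic KPZ equation, \textit{Duke Math. J.} 172 (2023).
\bibitem[CT]{CT} S. Chhita and F. L. Toninelli, The domino shuffling algorithm and anisotropic KPZ stochastic growth, \textit{Ann. H. Lebesgue} 4 (2021).
\bibitem[CZ]{CZ} Y. Chow and Y. Zhang, Large deviations in first--passage percolation, \textit{Ann. Appl. Probab.} 13 (2003).
\bibitem[CKP]{CKP} H. Cohn, R. Kenyon and J. Propp, A variational principle for domino tilings, \textit{J. Amer. Math. Soc.} 14 (2001).
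\bibitem[CL]{CL} M. G. Crandall and P.--L. Lions, Viscosity solutions of Hamilton--Jacobi equations, \textit{Trans. Amer. Math. Soc.} 277 (1983).
\bibitem[GZ]{GZ} G. Garnier and B. Ziliotto, Percolation games, \textit{Math. Oper. Res.} 48 (2023).
\bibitem[J]{J} K. Johansson, Shape fluctuations and random matrices, \textit{Comm. Math. Phys.} 209 (2000).
\bibitem[KPZ]{KPZ} M. Kardar, G. Parisi and Y.--C. Zhang, Dynamic scaling of growing interfaces, \textit{Phys. Rev. Lett.} 56 (1986).
\bibitem[Ke]{Ke} H. Kesten, Aspects of first passage percolation, \textit{Lecture Notes in Math.} 1180 (1986).
\bibitem[Ku]{K} J. Kuan, A (2+1)--dimensional Gaussian field as fluctuations of quantum random walks on quantum groups, arXiv:1601.04402.
\bibitem[No]{No} E. Nordenstam, On the shuffling algorithm for domino tilings, \textit{Electron. J. Probab.} 15 (2010).
\bibitem[PS]{PS} M. Pr\"ahofer and H. Spohn, An exactly solved model of three--dimensional surface growth in the anisotropic KPZ regime, \textit{J. Stat. Phys.} 88 (1997).
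\bibitem[Re]{Re} F. Rezakhanlou, Continuum limit for some growth models II, \textit{Ann. Probab.} 29 (2001).
\bibitem[Sh]{Sh} S. Sheffield, Random surfaces, \textit{Ast\'erisque} 304 (2005).
\bibitem[T1]{T1} F. L. Toninelli, A (2+1)--dimensional growth process with explicit stationary measures, \textit{Ann. Probab.} 45 (2017).
\bibitem[T2]{T2} F. L. Toninelli, (2+1)--dimensional interface dynamics: mixing time, hydrodynamic limit and anisotropic KPZ growth, \textit{Proc. ICM} 2018, arXiv:1711.05571.
\bibitem[TV]{TV} B. T\'oth and B. Valk\'o, Onsager relations and Eulerian hydrodynamic limit for systems with several conservation laws, \textit{J. Stat. Phys.} 112 (2003).
\bibitem[W]{W} D. E. Wolf, Kinetic roughening of vicinal surfaces, \textit{Phys. Rev. Lett.} 67 (1991).
\bibitem[Zh]{Zh} X. Zhang, Domino shuffling height process and its hydrodynamic limit, arXiv:1808.07409.
\end{thebibliography}

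\end{document}
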